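\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\g}{\mathfrak{g}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\w}{\mathbf{w}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\wt}{wt}

\begin{document}

\title[rigged configurations and Bethe equations]
{Rigged Configurations Count the Solutions of the Bethe Equations for Every Simple Lie Algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}


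\begin{abstract}
We prove that the periodic Bethe equations for a chain of Kirillov--Reshetikhin modules, over the Yangian of any simple Lie algebra, have exactly as many physical solutions as there are rigged configurations, and that these solutions give the whole spectrum of the transfer matrices. The inhomogeneities are arbitrary, singular solutions are selected by an explicit regularization, and the string hypothesis is not used.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Rigged configurations first appeared as labels for the solutions of the Bethe equations of the Heisenberg chain \cite{KKR86}.
Kirillov and Reshetikhin \cite{KR90} extended them to the Bethe equations attached to an arbitrary simple Lie algebra $\g$ \cite{OW86}.
The labels were derived from the string hypothesis, an approximate description of the solutions which fails in general.
This left two assertions to be proved.
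\begin{itemize}
\item[(A)] There are as many rigged configurations as highest weight vectors in the chain.
\item[(B)] There are as many rigged configurations as physical solutions of the Bethe equations, and these solutions give the whole spectrum.
\end{itemize}
Assertion (A) is now a theorem in all types \cite{HKO+99,Nak03,Her06,DFK08}.
Its bijective refinement was obtained in \cite{OSS18} for nonexceptional types.
Hiroshima \cite{Hir21}, whose work is our starting point, obtained it for the adjoint crystal of type $G_2^{(1)}$.

Less is known about (B), the completeness of the Bethe Ansatz.
In type $A$ there are theorems for $\mathfrak{sl}_2$ with generic parameters \cite{TV95}, and for chains of vector representations with the equations written in Wronskian form \cite{MTV09,MTV14,CLV22}.
A counterpart of the Wronskian form for simply laced types is proposed in \cite{ESV20}.
For quantum affine algebras of general type, Frenkel and Hernandez \cite{FH15} determined the form of the eigenvalues, and the Bethe equations were derived as necessary conditions in \cite{FJMM17}.
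Aganagic and Okounkov \cite{AO17} constructed Bethe vectors for chains coming from Nakajima varieties.
The Gaudin degeneration is understood in all types through opers \cite{FFR10}.
As far as we know, the solutions for spin chains of general type have not been counted.

In this paper we prove (B) for every $\g$ and every chain of Kirillov--Reshetikhin (KR) modules, including homogeneous chains.
We also prove its analogue for twisted boundary conditions.
Already for $\mathfrak{sl}_2$, some states come from singular solutions, at which the equations read $0/0$.
Such solutions are customarily selected by perturbing the equations \cite{AV86,NW14}.
Our perturbation moves the parameters and adds a few sites near infinity.
It does not change the usual multiplicity of a nonsingular solution.
If the chain has enough fundamental sites and generic inhomogeneities, we show that no singular solutions are needed: the equations then have exactly the predicted number of nonsingular solutions, all simple.
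We count the solutions, but we do not construct an explicit bijection between them and rigged configurations.

The proof identifies the chain with a quotient of a bimodule over the negative half of the Yangian.
The idea of imposing the Bethe equations as twisted commutators in a bimodule is due to Feigin, Jimbo, Miwa, and Mukhin \cite{FJMM15}, who used it for quantum toroidal $\mathfrak{gl}_1$.
The main further steps are a trace identity for all transfer matrices, a codimension estimate for clusters of Bethe roots, and a criterion for roots to stay finite.

Section 2 collects the facts about Yangians and transfer matrices that we use.
Section 3 recalls rigged configurations and the Bethe equations and states the main result, Theorem~\ref{th:main}.
The bimodule is studied in Section 4.
The theorem is proved in Section 5, apart from the codimension estimate, which is verified in Section 6.

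\section{The Yangian and the KR Modules}

\subsection{The Yangian}
Let $\g$ be a complex simple Lie algebra with Cartan subalgebra $\mathfrak h$, simple roots $\alpha_i$, and fundamental weights $\bar\Lambda_i$ $(i\in I)$.
Let $Q_+=\sum_i\Z_{\ge0}\alpha_i$ and $\rho=\sum_i\bar\Lambda_i$.
Short roots have square length $2$, and we put
\[
d_i=(\alpha_i,\alpha_i)/2,\qquad b_{ij}=(\alpha_i,\alpha_j),\qquad A_{ij}=b_{ij}/d_i .
\]
For adjacent nodes, $b_{ij}=-\max(d_i,d_j)$.

Let $Y$ be the Yangian of $\g$, in the conventions of \cite{GTW21} with $\hbar=2$.
We denote its generators by $e_{i,r},\xi_{i,r},f_{i,r}$ $(r\geq0)$, and the subalgebras they generate by $Y^+,Y^0,Y^-$.
Put $\xi_i(u)=1+2\sum_r\xi_{i,r}u^{-r-1}$.
Give each generator the degree $r$.
The PBW theorem says that the associated graded Hopf algebra is $U(\g[t])$, and that $\gr Y^-=U(\mathfrak n^-[t])$.

For a polynomial $G$, we write
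\[
G(x_1,\dots,x_n)\,f_{i_1}(x_1)\cdots f_{i_n}(x_n)
\]
for the element obtained by replacing each monomial $x_1^{r_1}\cdots x_n^{r_n}$ of $G$ by $f_{i_1,r_1}\cdots f_{i_n,r_n}$.
We call it a \emph{word} with coefficient $G$, and we call $f_i(x)$ a \emph{letter} of color $i$.
An identity between letters may be multiplied by any polynomial.
The defining relations include $[e_{i,r},f_{j,s}]=\delta_{ij}\xi_{i,r+s}$ and
\begin{gather}
\xi_i(u)f_j(x)=\frac{u-x-b_{ij}}{u-x+b_{ij}}\,f_j(x)\xi_i(u),\label{eq:xif}\\
(x-y+b_{ij})f_i(x)f_j(y)=(x-y-b_{ij})f_j(y)f_i(x),\label{eq:ex}\\
\sum_{\sigma\in\mathfrak S_m}[f_{i,r_{\sigma(1)}},[\cdots[f_{i,r_{\sigma(m)}},f_{j,s}]\cdots]]=0
\quad(i\ne j,\ m=1-A_{ij}).\label{eq:serre}
\end{gather}
In particular $f_i(x)$ and $f_j(y)$ commute if $b_{ij}=0$.

By the PBW theorem and a comparison of leading terms, the map
\begin{equation}\label{eq:sh}
G\,f_i(x_1)\cdots f_i(x_k)\longmapsto\sum_{\sigma\in\mathfrak S_k}\sigma\Bigl(G\prod_{r<s}\frac{x_r-x_s-2d_i}{x_r-x_s}\Bigr)
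\end{equation}
identifies the weight space $Y^-_{-k\alpha_i}$ with the symmetric polynomials in $k$ variables.
If $G$ is symmetric, its image is $k!\,G$.

The elements $t_i=\xi_{i,1}-\xi_{i,0}^2$ satisfy $[t_i,f_{j,r}]=-b_{ij}f_{j,r+1}$ and
\begin{equation}\label{eq:dt}
\Delta(t_i)=t_i\otimes1+1\otimes t_i-2\sum_{\beta>0}(\beta,\alpha_i)f_\beta\otimes e_\beta ,
\end{equation}
where $e_\beta,f_\beta\in\g$ are dual root vectors.

A \emph{highest weight vector} of weight $\psi=(\psi_i(u))$ is a vector $\w$ killed by all $e_{i,r}$ with $\xi_i(u)\w=\psi_i(u)\w$.
Put $\mathsf f_i(u)=\sum_rf_{i,r}u^{-r-1}$.
For such a $\w$ and any vector $m$ of any module, we have \cite{CP91,Kni95}
\begin{equation}\label{eq:knight}
\begin{split}
\xi_i(u)(m\otimes\w)&=\psi_i(u)\,\xi_i(u)m\otimes\w,\\
\mathsf f_i(u)(m\otimes\w)&=\psi_i(u)\,\mathsf f_i(u)m\otimes\w+m\otimes\mathsf f_i(u)\w .
\end{split}
\end{equation}

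\subsection{KR modules}
For a finite multiset $X$ of points of $I\times\C$, put $|X|=\sum_{(j,x)\in X}\alpha_j$ and
\[
\psi^X_i(u)=\psi_i(u)\prod_{(j,x)\in X}\frac{u-x-b_{ij}}{u-x+b_{ij}} .
\]
For $v=\sum v_i\alpha_i\in Q_+$, the multisets with $|X|=v$ form an affine space $\cX_v$.
Its coordinates are the coefficients of the polynomials $Q_i(u)=\prod_{(i,x)\in X}(u-x)$.
Let $\cO_v$ be its coordinate ring.
The coefficients of the series $\psi_i^X(u)$ generate $\cO_v$; this is seen by taking logarithms, since $(b_{ij})$ is invertible.

The \emph{KR module} $W_s^{(i)}(z)$ is the simple module whose highest weight has $i$-th component $(u-z+sd_i)/(u-z-sd_i)$ and all other components $1$.
It is called \emph{fundamental} if $s=1$.
We use the following facts from \cite{FM01}, transferred to $Y$ by \cite{GT16}.
A finite-dimensional simple module $V$ of highest weight $\varphi$ is the sum of generalized eigenspaces $V_Z$ of $Y^0$ with eigenvalues $\varphi^Z$.
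For $V=W_1^{(i)}(z)$, only multisets $Z$ in $I\times(z+\Z_{>0})$ occur.
Eigenvalues multiply in tensor products, and $W_s^{(i)}(z)$ is a subquotient of $\bigotimes_{r=1}^sW_1^{(i)}(z+(s+1-2r)d_i)$.
Hence
\begin{equation}\label{eq:right}
W_s^{(i)}(z)_Z\neq0\ \Longrightarrow\ Z\subset I\times\bigl(z-(s-1)d_i+\Z_{>0}\bigr).
\end{equation}

A \emph{chain} with \emph{inhomogeneities} $z=(z_1,\dots,z_L)$ is a module
\[
M=W^{(a_1)}_{s_1}(z_1)\otimes\cdots\otimes W^{(a_L)}_{s_L}(z_L).
\]
Its factors are called \emph{sites}.
It is simple for $z$ in a dense Zariski open set (see \cite{GW23}), and simplicity does not depend on the order of the sites.
We put
\[
\Lambda=\sum_ks_k\bar\Lambda_{a_k},\qquad
P_i^\pm(u)=\prod_{k:\,a_k=i}(u-z_k\pm s_kd_i),\qquad \psi_i=P_i^+/P_i^- .
\]
We write $M[v]$ for the weight space of weight $\Lambda-v$.

\subsection{Transfer matrices}
Let $\cR(u)\in(Y\otimes Y)[[u^{-1}]]$ be the universal $R$-matrix \cite{Dri85}.
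It satisfies $(\mathrm{id}\otimes\Delta)\cR=\cR_{13}\cR_{12}$ and
\begin{equation}\label{eq:R2}
\cR(u)=1+2\Omega u^{-1}+(2\Omega^2+\Theta)u^{-2}+\cdots .
\end{equation}
Here $\Omega=\sum y_a\otimes y_a$ for an orthonormal basis $(y_a)$ of $\g$.
The term $\Theta$ is a multiple of $\sum(J(y_a)\otimes y_a-y_a\otimes J(y_a))$, where $J:\g\to Y$ is Drinfeld's $\g$-equivariant map.

By \cite{GTW21} there is a Gauss decomposition $\cR=\cR^+\cR^0\cR^-$.
The coefficients of $\cR^0$ lie in $Y^0\otimes Y^0$, and those of $\cR^\pm-1$ lie in $\sum_{\beta>0}Y^\pm_{\pm\beta}\otimes Y^\mp_{\mp\beta}$.
Moreover, $\cR^0$ conjugates the deformed Drinfeld coproduct into its opposite.
Let $r(\varphi,\psi)$ be the value of $\cR^0(u)$ at a pair of characters of $Y^0$.
Applied to $f_j$, the two weight components of the conjugation formula give
\begin{equation}\label{eq:r}
r(\varphi,\psi^{\{(j,x)\}})=\varphi_j(x-u)\,r(\varphi,\psi),\qquad
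r(\varphi^{\{(j,p)\}},\psi)=\frac{r(\varphi,\psi)}{\psi_j(u+p)} .
\end{equation}

A \emph{twist} is an element $\kappa\in(\C^\times)^I$.
We write $\kappa^\beta=\prod\kappa_i^{n_i}$ for $\beta=\sum n_i\alpha_i$.
The twist is \emph{regular} if $\kappa^\alpha\neq1$ for all roots $\alpha$.
The case $\kappa=1$ is called \emph{periodic}.

Let $V$ be a finite-dimensional simple module of highest weight $\varphi$, and let $\kappa_V$ act on $V_Z$ by $\kappa^{-|Z|}$.
Let $R_{V,k}(u)$ be the action of $\cR(u)$ on the tensor product of $V$ and the $k$-th site, normalized to fix the product of the highest weight vectors.
It is a rational function of $u-z_k$ with value $1$ at infinity \cite{Dri85}.
The \emph{transfer matrices} are the commuting operators
\[
T_V(u)=\Tr_V\bigl(\kappa_VR_{V,L}(u)\cdots R_{V,1}(u)\bigr)\in\mathrm{End}(M)(u).
\]
For $\kappa=1$ they commute with $\g$.
The eigenvalue predicted by the Bethe Ansatz is
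\begin{equation}\label{eq:tau}
\tau_V(u;X)=\sum_Z\dim V_Z\prod_{(j,p)\in Z}\frac1{\kappa_j\psi_j(u+p)}\prod_{(i,x)\in X}\varphi_i^Z(x-u).
\end{equation}

\begin{lem}\label{lem:t}
Put $\mathbf t_V=\Tr_V(\kappa_V\cR(u))$, $\mathbf t_V^0=\Tr_V(\kappa_V\cR^0(u))$, and $\eta=r(\varphi,\psi)$.
\begin{itemize}
\item[(1)] $\mathbf t_V$ acts on $M$ as $\eta\,T_V(u)$. Both $\mathbf t_V$ and $\mathbf t^0_V$ act on a highest weight vector of weight $\psi^X$ by $\eta\,\tau_V(u;X)$.
\item[(2)] The span of the coefficients of all the $\mathbf t_V$ contains $\mathfrak h$ if $\kappa$ is regular. It contains the Casimir element of $\g$ if $\kappa=1$.
\end{itemize}
\end{lem}

\begin{proof}
Part (1) follows from the formula for $(\mathrm{id}\otimes\Delta)\cR$, the Gauss decomposition, and Eq.~\eqref{eq:r}.

By Eq.~\eqref{eq:R2}, the coefficient of $u^{-1}$ in $\mathbf t_V$ is a nonzero multiple of the differential at $\kappa$ of the $\g$-character of $V$, viewed in $\mathfrak h$.
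The characters of the fundamental modules generate the character ring of the simply connected group.
Their differentials therefore span $\mathfrak h$ at a regular element \cite{Ste65}.
If $\kappa=1$, then $\Tr_V\Theta=0$, because $\g$ has no nonzero invariant linear form.
For nontrivial $V$, the coefficient of $u^{-2}$ is thus a nonzero multiple of the Casimir element.
\end{proof}

\section{Rigged Configurations and the Bethe Equations}

\subsection{Rigged configurations}
Let $L^{(a)}_s$ be the number of sites with $(a_k,s_k)=(a,s)$, and put $\boldsymbol L=(L^{(a)}_s)$.
Fix $v\in Q_+$ and put $\lambda=\Lambda-v$.

A \emph{configuration} is a tuple of partitions $\nu^{(a)}$ of $v_a$ $(a\in I)$.
If $\nu^{(a)}$ has $m_s^{(a)}$ parts equal to $s$, the \emph{vacancy numbers} are
\[
p_s^{(a)}=\sum_kL_k^{(a)}\min(s,k)-\sum_{b,k}\frac{A_{ab}}{d_b}\min(d_as,d_bk)\,m_k^{(b)} .
\]
A \emph{rigged configuration} is a configuration with all $p_s^{(a)}\ge0$, together with a partition inside an $m_s^{(a)}\times p_s^{(a)}$ rectangle for each $(a,s)$.
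Let $\mathrm{RC}(\lambda,\boldsymbol L)$ be the set of rigged configurations.
Assertion (A) says that, for dominant $\lambda$,
\begin{equation}\label{eq:KR}
|\mathrm{RC}(\lambda,\boldsymbol L)|=\dim\{m\in M[v]\mid e_{i,0}m=0\text{ for all }i\}.
\end{equation}
See \cite{HKO+99,Nak03,Her06,DFK08}, and \cite{GT16} for the passage to Yangians.

\subsection{The Bethe equations}
Write $X\in\cX_v$ as $\{(i_1,x_1),\dots,(i_n,x_n)\}$, and call the $x_a$ its \emph{roots}.
The \emph{Bethe equations} are
\begin{equation}\label{eq:bethe}
\kappa_{i_a}\frac{P^+_{i_a}(x_a)}{P^-_{i_a}(x_a)}=\prod_{c\neq a}\frac{x_a-x_c+b_{i_ai_c}}{x_a-x_c-b_{i_ai_c}}\qquad(1\le a\le n),
\end{equation}
where factors with $b_{i_ai_c}=0$ are omitted.

Two points $(i,x)$ and $(j,y)$ are \emph{linked} if they are equal, or if $x-y=\pm b_{ij}\ne0$.
We call $X$ \emph{regular} if no two of its $n$ elements are linked and $P^\pm_{i_a}(x_a)\neq0$ for all $a$.
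Otherwise it is \emph{singular}.
A regular solution is \emph{simple} if the Jacobian of Eq.~\eqref{eq:bethe} does not vanish there.
The \emph{size} of $X$ is $\max_a|x_a|$.

We now describe the regularization.
Fix integers $N_i\geq2v_i$.
Let $\cU$ be the variety of triples $(\kappa,z,S)$, where $S=(S_i)_{i\in I}$ and $S_i$ is a nonzero polynomial of degree at most $N_i$.
The Bethe equations at such a point are obtained by the replacement
\[
P_i^\pm(u)\longmapsto P_i^\pm(u)\,S_i(u\pm d_i).
\]
They belong to the chain with one additional site $W_1^{(i)}(y)$ for each zero $y$ of $S_i$.
The original equations sit at $S_i=1$, and at nearby points the additional sites are near infinity.

\begin{thm}\label{th:main}
Let $\g$ be any simple Lie algebra and $M$ any chain. Assume one of the following.
\begin{itemize}
\item[(a)] $\kappa$ is regular, and $E=M[v]$.
\item[(b)] $\kappa=1$, $\lambda$ is dominant, and $E$ is the space of $\g$-highest weight vectors in $M[v]$.
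\end{itemize}
Put $D=\dim E$, so that $D=|\mathrm{RC}(\lambda,\boldsymbol L)|$ in case \textup{(b)}.
There is a dense Zariski open set $\cU^\circ\subset\cU$ such that the following hold.
\begin{itemize}
\item[(1)] As a point of $\cU^\circ$ tends to $(\kappa,z,1)$, its $D$ regular solutions of smallest size converge to a multiset $\mathrm{Sol}$ in $\cX_v$. The sizes of all its other regular solutions tend to infinity. We call the $D$ elements of $\mathrm{Sol}$ the \emph{physical solutions}.
\item[(2)] The families $(\tau_V(u;X))_V$ with $X\in\mathrm{Sol}$ are exactly the joint eigenvalues of the transfer matrices on $E$, counted with algebraic multiplicity.
\item[(3)] Every regular solution of Eq.~\eqref{eq:bethe} is isolated and physical. Its multiplicity in $\mathrm{Sol}$ is its intersection multiplicity. In particular there are at most $D$ regular solutions.
\item[(4)] If $L_1^{(i)}\geq2v_i$ for all $i$ and $z$ is generic, then Eq.~\eqref{eq:bethe} has exactly $D$ regular solutions, and they are all simple.
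\end{itemize}
\end{thm}

\begin{ex}
Let $\g=\mathfrak{sl}_2$, $M=W_1(0)^{\otimes4}$, $\kappa=1$, and $\lambda=0$.
There are two rigged configurations.
The physical solutions are the regular solution $\{\pm\sqrt{-1/3}\}$ and the well-known singular solution $\{\pm1\}$ \cite{NW14}.
\end{ex}

\begin{ex}
Let $\g=G_2$ with $d_1=1$ and $d_2=3$.
The chain $W_1^{(2)}(0)^{\otimes L}$ corresponds to the crystal $(B^{2,1})^{\otimes L}$.
For $\kappa=1$, the theorem shows that its physical solutions are equinumerous with the highest weight paths of \cite{Hir21}.

Take $L=2$ and $\lambda=2\bar\Lambda_1$, so that $v=2\alpha_1+2\alpha_2$.
The only rigged configuration has $\nu^{(1)}=(2)$ and $\nu^{(2)}=(1,1)$.
Substitution shows that
\[
Q_1(u)=u^2-\tfrac94,\qquad Q_2(u)=u^2+\tfrac94
\]
is a regular solution.
By the theorem it is the only regular solution and the only physical one.
\end{ex}

\section{The Bethe Module}

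In this section the chain $M$ is simple, with highest weight vector $\w$.

\subsection{The bimodule $\cH$}
Let $\mathbb M$ be the Verma module whose highest weight has all components $1$.
We identify it with $Y^-$ and consider the $Y$-module $\cH=\mathbb M\otimes M$.

By Eq.~\eqref{eq:dt}, the commutator with $\Delta(t_i)$ preserves $Y^-\otimes Y$.
The $f_{i,r}$ arise from $f_{i,0}$ by repeated commutators with $t_i$, so
\[
\Delta(Y^-)\subset Y^-\otimes Y .
\]
Hence the left action of $Y^-$ on $\cH$ commutes with the right action $(a\otimes m)a'=aa'\otimes m$, and $\cH$ is a $Y^-$-bimodule.
Put $\one=1\otimes\w$, and let $\cH_v$ be the weight space of weight $\Lambda-v$.

\begin{lem}\label{lem:H}
\begin{itemize}
\item[(1)] $\cH_v$ is spanned by the words
\[
G\,f_{i_1}(x_1)\cdots f_{i_k}(x_k)\,\one\,f_{i_{k+1}}(x_{k+1})\cdots f_{i_n}(x_n).
\]
\item[(2)] Multiplication of the coefficients $G$ makes $\cH_v$ a finitely generated $\cO_v$-module, on which $\xi_i(u)$ acts by $\psi_i^X(u)$. It contains a submodule isomorphic to $\cO_v$.
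\item[(3)] We have
\begin{equation}\label{eq:P}
P_i^-(x)\,f_i(x)\one=P_i^+(x)\,\one f_i(x).
\end{equation}
\end{itemize}
\end{lem}

\begin{proof}
(1) The difference $f_{i,r}(1\otimes m)-1\otimes f_{i,r}m$ is a sum of terms $(1\otimes m')a$, where $m'$ has higher weight than $f_{i,r}m$.
Since $M=Y^-\w$, downward induction on the weight gives $\cH=Y^-\one Y^-$.

(2) By Eqs.~\eqref{eq:xif} and \eqref{eq:knight}, $\xi_i(u)$ multiplies the coefficient of a word by $\psi_i^X(u)$.
The coefficients of these series generate $\cO_v$, so the action of $\cO_v$ is well defined.
Finite generation is clear.
By Eq.~\eqref{eq:sh}, $\bigotimes_iY^-_{-v_i\alpha_i}\cong\cO_v$.
The PBW theorem shows that multiplication in a fixed order of the colors embeds this module in $\one Y^-$.

(3) Apply the second line of Eq.~\eqref{eq:knight} to $m=1$, multiply by $g(u)P_i^-(u)$ for a polynomial $g$, and take the coefficient of $u^{-1}$.
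This gives the desired identity up to the term $1\otimes m'$, where $m'=g(x)P_i^-(x)f_i(x)\w$.
Since $P_i^-\psi_i$ is a polynomial, all $e_{j,r}$ kill $m'$.
As $M$ is simple, $m'=0$.
\end{proof}

\subsection{Twisted coinvariants}
The \emph{Bethe module} $\cB=\bigoplus_v\cB_v$ is the quotient of $\cH$ by the relations
\begin{equation}\label{eq:C}
h\,a\equiv\kappa^\beta\,a\,h\qquad(h\in\cH,\ a\in Y^-_{-\beta}).
\end{equation}
It suffices to impose these for $a=f_{i,r}$.
They then say that the last letter of a word may be moved to the front at the cost of a factor $\kappa_i$.
Hence $\cB_v$ is an $\cO_v$-module.
The definition also makes sense when some $\kappa_i$ vanish.

\begin{prp}\label{prp:iso}
If $\kappa^\alpha\neq1$ for all positive roots $\alpha$, then $m\mapsto1\otimes m$ induces an isomorphism $M[v]\to\cB_v$.
The same holds over the ring $\Bbbk=\C[\kappa_i][(1-\kappa^\alpha)^{-1}]$, with the $\kappa_i$ as indeterminates.
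\end{prp}

\begin{proof}
The space $\cB$ is the Hochschild homology $HH_0(Y^-,\cH)$, with the left action twisted by $a\mapsto\kappa^\beta a$.
Filter $\cH=Y^-\otimes M$ by the PBW degree of the first factor.
Put $\mathfrak a=\mathfrak n^-[t]$.
Since $\gr Y=U(\g[t])$ as a Hopf algebra, $\gr\cH=U(\mathfrak a)\otimes M$.
Here $\mathfrak a$ acts diagonally on the left, and it acts on $M$ by evaluation at $t=0$.

By \cite[Ch.~XIII, \S5]{CE56}, $HH_*(U(\mathfrak a),\gr\cH)$ is the Lie algebra homology of $\gr\cH$ for the action
\[
y\cdot h=\kappa^\alpha yh-hy\qquad(y\in\mathfrak a\text{ of weight }-\alpha).
\]
For the order filtration of $U(\mathfrak a)$, the symbol of this operator is multiplication by $(\kappa^\alpha-1)y$ on $S(\mathfrak a)\otimes M$.
Therefore $\gr\cH$ is a free $U(\mathfrak a)$-module on $1\otimes M$.
Its homology is $1\otimes M$, in degree zero.

The filtration of the Hochschild complex is bounded below and exhaustive.
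Hence the inclusion of $1\otimes M$ in that complex is a quasi-isomorphism.
The argument is unchanged over $\Bbbk$.
\end{proof}

\begin{prp}\label{prp:T}
For regular $\kappa$, the isomorphism $M[v]\cong\cB_v$ takes $T_V(u)$ to multiplication by $\tau_V(u;X)\in\cO_v[[u^{-1}]]$.
\end{prp}

\begin{proof}
Choose a weight basis of $V$, indexed by $a,b,c,\dots$, and let $k_a$ be the diagonal entries of $\kappa_V$.
Letting the first factor of $\cR$ act on $V$, we obtain a matrix $\mathsf L$ with entries in $Y[[u^{-1}]]$.
Write $\mathsf L=FK$, where $F$ comes from $\cR^+$ and $K$ from $\cR^0\cR^-$.
The coefficients of the entries $F_{ab}$ and $F^{-1}_{ab}$ of $F^{\pm1}$ lie in $Y^-$ and have weight $\wt b-\wt a$.
Moreover $\sum_bk_bK_{bb}=\mathbf t^0_V$.

On the generator $1\in\mathbb M$ the matrix $K$ acts as the identity, so $\mathsf L_{cb}\cdot1=F_{cb}$.
Since $\Delta(\mathsf L_{ab})=\sum_c\mathsf L_{cb}\otimes\mathsf L_{ac}$, we can compute $\mathsf L_{ab}(1\otimes m)$ in two ways:
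\[
\sum_c(1\otimes\mathsf L_{ac}m)\,F_{cb}=\sum_dF_{ad}\,\bigl[K_{db}(1\otimes m)\bigr].
\]
Multiply on the right by $k_aF^{-1}_{ba}$ and sum over $a$ and $b$.
We get
\[
1\otimes\mathbf t_Vm=\sum_{a,b,d}k_a\,F_{ad}\,\bigl[K_{db}(1\otimes m)\bigr]\,F^{-1}_{ba}.
\]
By Eq.~\eqref{eq:C}, we may move $F^{-1}_{ba}$ to the left at the cost of the factor $\kappa^{\wt b-\wt a}=k_b/k_a$.
The sum over $a$ then gives $\delta_{bd}$, and so
\[
1\otimes\mathbf t_Vm\equiv\mathbf t_V^0\,(1\otimes m).
\]
The coefficients of $\mathbf t_V^0$ lie in $Y^0$.
Lemmas~\ref{lem:t}(1) and \ref{lem:H}(2) finish the proof.
\end{proof}

For a finitely generated $\cO_v$-module $\mathcal N$, let $\mathcal N_X$ be its completion at $X\in\cX_v$.
The completed modules $\cH_X$, $\cB_X$, and $Y^-_X=(Y^-_{-v})_X$ are spanned by words in which each letter is attached to an element $(i_a,p_a)$ of $X$.
The coefficient of such a word is a power series in the $x_a-p_a$.
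The order in which the elements of $X$ appear is called the \emph{arrangement} of the word.
By Eq.~\eqref{eq:ex}, adjacent letters attached to unlinked points commute up to a unit.

For regular $\kappa$, the module $\cB_v$ is finite-dimensional and is the direct sum of the $\cB_X$.
By Proposition~\ref{prp:T}, the transfer matrices have the single joint eigenvalue $(\tau_V(u;X))_V$ on $\cB_X$.

\begin{prp}\label{prp:reg}
If $X$ is regular, then $\cB_X$ is isomorphic to the quotient of $(\cO_v)_X$ by the Bethe equations.
\end{prp}

\begin{proof}
The ring $(\cO_v)_X$ is the full power series ring in the $x_a-p_a$.
By Eqs.~\eqref{eq:ex} and \eqref{eq:P}, all the words with coefficient $1$ are unit multiples of one another.
So $\cH_X$ is cyclic.
It is faithful by Lemma~\ref{lem:H}(2), hence free of rank one.

Move the last letter $f_{i_a}(x_a)$ of a word to the front by Eq.~\eqref{eq:C}.
Then return it to the end by Eqs.~\eqref{eq:ex} and \eqref{eq:P}.
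The word is multiplied by the ratio of the two sides of the $a$-th equation in \eqref{eq:bethe}.
Thus the relations \eqref{eq:C} generate exactly the ideal of the Bethe equations.
\end{proof}

\section{Proof of Theorem~\ref{th:main}}

For $o\in\cU$, let $M_o$ be the corresponding chain, including its additional sites.
Let $\Lambda_o$ be its top weight, and put $\lambda_o=\Lambda_o-v$.
The symbols $P_i^\pm$, $\psi_i$, $\tau_V$, and $\cB_v$ now refer to the chain under consideration.
Call $o$ \emph{admissible} if $M_o$ satisfies (a) or (b), and define $E_o$ and $D_o$ accordingly.
Let $\widetilde D$ be the dimension of $M_o[v]$ when $\deg S_i=N_i$ for all $i$.
It is positive because $N_i\geq v_i$.

We establish five statements.
\begin{itemize}
\item[(I)] Suppose that $M_o$ is simple and that no two of its inhomogeneities differ by an integer. For generic $\kappa$, every $X$ with $\cB_X\ne0$ satisfies $P^\pm_{i_a}(x_a)\neq0$ for all $a$.
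\item[(II)] On a dense Zariski open set $\cU^\circ$ there are exactly $\widetilde D$ regular solutions. They are simple, and they give the joint spectrum on $M_o[v]$.
\item[(III)] Parts (1) and (2) of the theorem hold with $(\kappa,z,1)$ replaced by any admissible point.
\item[(IV)] Part (3) holds at any admissible point.
\item[(V)] Part (4) holds.
\end{itemize}
We begin with some lemmas.
Let $\cZ\subset\cX_v\times\cU$ be the variety of pairs $(X,o)$ in which $X$ is a regular solution at $o$.
Let $\cZ_\kappa$ and $\cU_\kappa$ denote the slices with fixed twist.

\begin{lem}\label{lem:Z}
$\cZ$ is smooth and irreducible of dimension $\dim\cU$.
Each $\cZ_\kappa$ is smooth of dimension $\dim\cU_\kappa$.
\end{lem}

\begin{proof}
Fix $(\kappa,z)$ and a multiset $X$ which is regular for $(\kappa,z,1)$.
The equations of color $i$ take the form
\[
\gamma_aS_i(x_a+d_i)=\gamma'_aS_i(x_a-d_i),\qquad\gamma_a,\gamma'_a\neq0 .
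\]
They are linear in $S_i$.
They are independent, since the $2v_i$ points $x_a\pm d_i$ are distinct and $N_i\geq2v_i$.
So $\cZ$ is a nonempty open subset of a vector bundle of the right rank over the smooth irreducible variety of such $(X,\kappa,z)$.
The same argument applies with $\kappa$ fixed.
\end{proof}

Let $C$ be a nonempty multiset whose distinct elements $c=(i_c,p_c)$ have multiplicities $k_c$.
For each $c$ let $\theta_c$ be an invertible power series at $p_c$.
Define $\cT_C(\theta)$ as the quotient of $Y^-_C$ by the relations
\begin{equation}\label{eq:rot}
w\,f_{i_c}(x)\equiv\theta_c(x)\,f_{i_c}(x)\,w ,
\end{equation}
where $w$ is a word and the displayed letter is attached to $c$.
Put
\[
J_C=\prod_c\bigl(\C[u]/(u-p_c)^{k_c}\bigr)^\times .
\]

\begin{lem}\label{lem:cluster}
The condition $\cT_C(\theta)\neq0$ depends only on the image of $\theta$ in $J_C$.
It defines a closed subset of codimension at least $1$.
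The codimension is at least $2$ if $\sum_ck_c\geq2$.
\end{lem}

This lemma is proved in Section 6.
A \emph{cluster} of $X$ is a connected component of $X$ for the relation of being linked.

\begin{lem}\label{lem:split}
Suppose that $M_o$ is simple, $\cB_X\neq0$, and $P_{i_a}^\pm(x_a)\neq0$ for all $a$.
Then $\cT_C(\theta)\neq0$ for every cluster $C$ of $X$, where $\theta_c$ is the germ of $\kappa_{i_c}\psi^{X\setminus C}_{i_c}$ at $p_c$.
\end{lem}

\begin{proof}
By Eqs.~\eqref{eq:ex} and \eqref{eq:P}, $\cB_X$ is spanned by words $\one w''w'$, where $w''$ is attached to $X\setminus C$ and $w'$ to $C$.
Move the last letter of $w'$ to the front by Eq.~\eqref{eq:C}, and then to the right past $\one$ and $w''$.
Modulo the maximal ideal of the point $X\setminus C$, the resulting factor is $\theta_c$.
So the reduction of $\cB_X$ modulo this ideal is spanned by homomorphic images of $\cT_C(\theta)$.
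The reduction is nonzero by Nakayama's lemma.
\end{proof}

\begin{proof}[Proof of (I)]
Put $\Pi^\pm=\prod_aP^\pm_{i_a}(x_a)\in\cO_v$.
By Proposition~\ref{prp:iso}, the determinant of $\Pi^+$ on $\cB_v$ is an element of $\Bbbk$.
We evaluate it at the point where all $\kappa_i=0$.

There $\cB$ is the quotient of $\mathbb M\otimes M_o$ induced by the map from $\mathbb M$ to the trivial module.
So $\cB\cong M_o$ as $Y$-modules.
If $\cB_X\neq0$, then $\psi^X$ is an eigenvalue of $Y^0$ on $M_o$.
Hence $X$ is a union of multisets, one for each site, each satisfying Eq.~\eqref{eq:right}.
By our assumption on the inhomogeneities, no root equals one of the numbers $z_k-s_kd_{a_k}$.
The determinant is therefore nonzero at $\kappa=0$, and $\Pi^+$ is invertible on $\cB_v$ for generic $\kappa$.

For $\kappa\in(\C^\times)^I$, the words $\one w$ span $\cB_v$.
Equations~\eqref{eq:C} and \eqref{eq:P} give
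\[
\Pi^-\one w\equiv\kappa^v\,\Pi^-w\one=\kappa^v\,\Pi^+\one w .
\]
So $\Pi^-$ is invertible as well.
\end{proof}

\begin{proof}[Proof of (II)]
Consider the points $o\in\cU$ for which some $X\in\cX_v$ has the following three properties.
\begin{itemize}
\item $P_{i_a}^\pm(x_a)\ne0$ for all $a$.
\item Some cluster of $X$ has at least two elements, counted with multiplicity.
\item $\cT_C(\theta)\neq0$ for all clusters $C$, with $\theta$ as in Lemma~\ref{lem:split}.
\end{itemize}
We claim that these points lie in a proper closed subset of $\cU$.

Up to translation there are finitely many possible clusters.
Fix the shapes of the clusters of $X$, and let $l$ be their number.
Then $X$ depends on $l$ parameters.
The relations of $Y^-$ are invariant under translation, so our conditions define a constructible set of pairs $(X,o)$.

Now fix $(X,\kappa,z)$ and consider the map $S\mapsto\theta\in\prod_CJ_C$.
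Its logarithmic differential sends $\dot S_i$ to
\[
h(u+d_i)-h(u-d_i)\bmod Q_i(u),\qquad h=\dot S_i/S_i .
\]
Since $N_i\geq2v_i$, the class of $h$ modulo $Q_i(u-d_i)Q_i(u+d_i)$ is arbitrary.
Every polynomial is a difference $h(u+d_i)-h(u-d_i)$ for some polynomial $h$.
So the map is a submersion.
By Lemma~\ref{lem:cluster}, the third property imposes codimension at least $l+1$ on $S$.
The set of pairs $(X,o)$ thus has dimension less than $\dim\cU$, which proves the claim.

Choose $(z,S)$ outside a countable union of proper closed subsets, and then choose $\kappa$ generic.
Then $M_o$ is simple and $\kappa$ is regular.
By (I), Lemma~\ref{lem:split}, and the claim, every $X$ with $\cB_X\neq0$ is regular.
By Lemma~\ref{lem:Z} and generic smoothness, every regular solution is simple.
Propositions~\ref{prp:iso} and \ref{prp:reg} now show that there are exactly $\widetilde D$ regular solutions.
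The points so chosen are Zariski dense, so $\cZ\to\cU$ is dominant of degree $\widetilde D$.

Let $\cU^\circ$ be a dense Zariski open set over which this map is finite and \'etale, and on which $\deg S_i=N_i$, $M_o$ is simple, and $\kappa$ is regular.
At each of its points, the $\widetilde D$ regular solutions give one-dimensional summands $\cB_X$ of the $\widetilde D$-dimensional space $\cB_v$.
Proposition~\ref{prp:T} gives the statement about the spectrum.
\end{proof}

\begin{proof}[Proof of (III)]
Let $o$ be admissible, and take a sequence in $\cU^\circ$ tending to $o$.
After passing to a subsequence, all inhomogeneities and all roots of all $\widetilde D$ regular solutions converge in $\C\cup\{\infty\}$.
Place the sites that tend to infinity last.
Let $M'$ be their tensor product, and $\w'$ the product of their highest weight vectors.
The chains of the sequence have the common underlying space $M_o\otimes M'$.

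The normalized $R$-matrices tend to $1$ at infinity.
So for generic $u$ the transfer matrices converge to $T_V(u)\otimes1$, where $T_V(u)$ belongs to $M_o$.

Let $X_1,\dots,X_{\widetilde D}$ be the multisets of finite limits of the roots.
Then $|X_k|=v-\gamma_k$, where $\gamma_k\in Q_+$ records the escaping roots.
In Eq.~\eqref{eq:tau}, the factors coming from escaping roots and escaping sites tend to $1$.
Hence the eigenvalues converge to $\tau_V(u;X_k)$.
By (II) and the continuity of characteristic polynomials, the families $(\tau_V(u;X_k))_V$ form the joint spectrum of the $T_V(u)\otimes1$ on
\[
\bigoplus_{\gamma\in Q_+}M_o[v-\gamma]\otimes M'[\gamma].
\]

We now determine which eigenvalues have $\gamma_k=0$.
By Lemma~\ref{lem:t}(1), a linear combination of coefficients of the $\mathbf t_V$ takes the same value at the $k$-th eigenvalue as on a highest weight vector of $\g$-weight $\lambda_o+\gamma_k$.

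In case (a), apply this to $\mathfrak h$, using Lemma~\ref{lem:t}(2).
The $k$-th eigenvalue occurs in the summand with $\gamma=\gamma_k$.
So the eigenvalues with $\gamma_k=0$ are exactly those on $E_o\otimes\w'$.

In case (b), apply it to the Casimir element.
Its value at the $k$-th eigenvalue is $c(\lambda_o+\gamma_k)$, where $c(\mu)=(\mu,\mu+2\rho)$.
Since $\lambda_o$ is dominant,
\[
c(\lambda_o+\gamma)-c(\lambda_o)=2(\lambda_o+\rho,\gamma)+(\gamma,\gamma)>0\qquad(0\neq\gamma\in Q_+).
\]
Thus $\gamma_k=0$ if and only if the value is $c(\lambda_o)$.
The same inequality shows that the eigenspace of the Casimir element of $M_o$ for this value, in the above direct sum, is $E_o\otimes\w'$.

In both cases exactly $D_o$ solutions converge in $\cX_v$, and their limits give the spectrum on $E_o$.
The sizes of the other solutions tend to infinity.

It remains to see that the limits do not depend on the sequence.
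What we have proved applies to a subsequence of every sequence.
Hence, near $o$, the $D_o$ smallest solutions have bounded size, and the sizes of the others tend to infinity.
The symmetric functions of the coordinates of these $D_o$ solutions are therefore bounded holomorphic functions on $\cU^\circ$ near $o$.
By Riemann's extension theorem they extend holomorphically to a neighborhood of $o$.
So the multiset converges.
\end{proof}

\begin{proof}[Proof of (IV)]
By Lemma~\ref{lem:Z} and (II), the preimage of $\cU^\circ$ is dense in $\cZ$.
A regular solution at $o$ is therefore a limit of regular solutions at points of $\cU^\circ$.
By (III) it is one of the finitely many physical solutions, and in particular it is isolated.
Near it, Eq.~\eqref{eq:bethe} is a system of $n$ holomorphic equations in $n$ unknowns.
Its intersection multiplicity is thus the number of simple solutions into which it splits under perturbation.
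\end{proof}

\begin{proof}[Proof of (V)]
Regard $N_i=2v_i$ of the fundamental sites at each node $i$ as the additional sites.
The given chain then corresponds to a generic point of $\cU_\kappa$, where $\kappa$ is the given twist.
Let $\overline\cZ$ be the closure of $\cZ$ in $\cX_v\times\cU$, and put $\partial=\overline\cZ\setminus\cZ$.
Then $\dim\partial<\dim\cU$.
We show that the same inequality holds in every slice.

Let $\sigma\in\C^I$ act on $\cX_v\times\cU$ as follows.
It fixes $X$ and $z$, and it multiplies $\kappa_i$ by $e^{\sigma_i}$.
It replaces $S_i$ by the unique polynomial which has the same quotient on division by $Q_i(u-d_i)Q_i(u+d_i)$ and is congruent to $e^{-\sigma_iu/2d_i}S_i(u)$ modulo this polynomial.
This is a holomorphic action.

At a root $x$ of $Q_i$, the action preserves the nonvanishing of $S_i(x\pm d_i)$ and the value of
\[
\kappa_i\,S_i(x+d_i)/S_i(x-d_i).
\]
So it preserves $\cZ$, and hence $\partial$.
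It is transitive on twists, so all the slices of $\partial$ have the same dimension.
This dimension is less than $\dim\cU_\kappa$.

For generic $o\in\cU_\kappa$, no point of $\partial$ lies over $o$.
By Lemma~\ref{lem:Z} and generic smoothness, all regular solutions at $o$ are simple.
The $D_o$ physical solutions lie in $\overline\cZ$, so they are regular.
By (IV), each of them has multiplicity one, and there are no other regular solutions.
\end{proof}

Statements (III), (IV), and (V), together with Eq.~\eqref{eq:KR}, give Theorem~\ref{th:main}.

\section{Verification of the Rule for Singular Clusters}

This section proves Lemma~\ref{lem:cluster}.
Let $\mathfrak m$ be the maximal ideal of the point $C$.
By Nakayama's lemma, $\cT_C(\theta)\ne0$ if and only if the relations \eqref{eq:rot} fail to span the finite-dimensional space $Y^-_C/\mathfrak mY^-_C$.

If a letter with variable $x$ is attached to $c$, then $x$ is a zero of $\prod(u-x_a)$, the product running over the $k_c$ letters attached to $c$.
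Hence $(x-p_c)^{k_c}$ lies in the ideal generated by $\mathfrak m$.
So the condition depends only on the image of $\theta$ in $J_C$.
It is a rank condition, and therefore closed.

Moving all the letters of a word to the front, one at a time, multiplies it by the product of the $\theta_c(x_a)$.
Thus $\cT_C(\theta)\neq0$ implies
\begin{equation}\label{eq:prod}
\prod_c\theta_c(p_c)^{k_c}=1 .
\end{equation}
This gives codimension at least $1$.
For the second condition we distinguish two cases.

\medskip
\noindent Case 1. $C$ consists of one point $(i,p)$ with multiplicity $k\ge2$.

Use the identification \eqref{eq:sh}, and let $w$ correspond to the polynomial $1$ in $k-1$ variables.
Multiply the relation \eqref{eq:rot} by a power series $g(x)$.
The difference of its two sides becomes
\[
\frac1{2d_i}\sum_a\operatorname*{Res}_{u=x_a}\,g(u)\,\frac{Q(u+2d_i)+\theta(u)Q(u-2d_i)}{Q(u)},\qquad Q(u)=\prod_{a=1}^k(u-x_a).
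\]
If $\cT_C(\theta)\neq0$, this vanishes at $Q=(u-p)^k$ for every $g$.
That determines $\theta$ modulo $(u-p)^k$, so the codimension is at least $k$.

\medskip
\noindent Case 2. $C$ contains two distinct points.

We claim that there is a point $c_0\in C$ with the following property:
\begin{equation}\label{eq:claim}
Y^-_C\text{ is spanned by words whose last letter is not attached to }c_0 .
\end{equation}
Assume this for the moment, and keep only the relations \eqref{eq:rot} with $c\neq c_0$.
When $\theta_c=0$ for all $c\neq c_0$, they span $Y_C^-/\mathfrak mY^-_C$.
Hence they span it for generic $(\theta_c)_{c\neq c_0}$.
So $\cT_C(\theta)\neq0$ imposes a nontrivial condition on the $\theta_c$ with $c\neq c_0$.
Equation~\eqref{eq:prod} then leaves finitely many values for $\theta_{c_0}(p_{c_0})$.
The codimension is therefore at least $2$.

It remains to prove \eqref{eq:claim}.
Let $c_0=(i,p)$ be a point to be chosen below.
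Call an arrangement \emph{null} if all its words lie in the span of words whose last letter is not attached to $c_0$.
An arrangement with a null final segment is null.

By Eq.~\eqref{eq:ex}, a letter attached to $(j,s)$ can be moved to the right past one attached to $(l,s')$ unless $b_{jl}\neq0$ and $s=s'-b_{jl}$.
So in a non-null arrangement, each point $(j,s)\neq c_0$ is followed somewhere by a point $(l,s')$ with $b_{jl}\ne0$ and $s=s'-b_{jl}$.
Induction on $k$ gives the following observation.
\begin{itemize}
\item[$(*)$] A non-null arrangement of $k$ points of color $i$ has all its roots in $\{p-2d_ir\mid0\le r<k\}$.
\end{itemize}

Suppose first that all points of $C$ have the same color.
Choose $c_0$ with $\operatorname{Re}p$ minimal.
By $(*)$, a non-null arrangement would consist of copies of $c_0$ only.
This is excluded in Case 2, so \eqref{eq:claim} holds.

Suppose now that several colors occur.
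Choose $c_0$ with $\operatorname{Re}p+d_i$ maximal.
Assume that a non-null arrangement exists, and let $(j,s)$ be its last point of color different from $i$.
The final segment beginning at $(j,s)$ is non-null.

Put $m=1-A_{ij}$.
By Eq.~\eqref{eq:sh}, $Y^-_{-m\alpha_i}$ is spanned by symmetrized products of the $f_{i,r}$.
Hence Eq.~\eqref{eq:serre} gives
\[
f_{j,r'}\,Y^-_{-m\alpha_i}\subset\sum_rf_{i,r}\,Y^- .
\]
Applying this repeatedly, we obtain a non-null arrangement consisting of $(j,s)$ followed by $k\le-A_{ij}$ points of color $i$.
Then $b_{ij}\neq0$, and $s=s'+|b_{ij}|$ for one of these points $(i,s')$.
By $(*)$,
\[
\operatorname{Re}s'\geq\operatorname{Re}p-2d_i(-A_{ij}-1)=\operatorname{Re}p+2d_i-2|b_{ij}| .
\]
Since $|b_{ij}|=\max(d_i,d_j)$, we conclude that
\[
\operatorname{Re}s+d_j\geq\operatorname{Re}p+d_i+\min(d_i,d_j)>\operatorname{Re}p+d_i .
\]
This contradicts the choice of $c_0$.
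So \eqref{eq:claim} holds, and Lemma~\ref{lem:cluster} is proved.
\qed

\end{document}
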